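\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb, enumitem}
\usepackage[breaklinks=true,colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand \br{\mathbb{R}}
\newcommand \bc{\mathbb{C}}
\newcommand \Span{\operatorname{Span}}
\newcommand \Exp{\operatorname{Exp}}
\newcommand \Tr{\operatorname{Tr}}
\newcommand \Cl{\mathrm{Cl}}
\renewcommand \Im{\operatorname{Im}}
\newcommand \<{\langle}
\renewcommand \>{\rangle}
\newcommand \tM{\overline{M}}
\newcommand \tR{\overline{R}}
\newcommand \gv{\mathfrak{v}}
\newcommand \gz{\mathfrak{z}}
\newcommand \ga{\mathfrak{a}}
\newcommand \gn{\mathfrak{n}}
\newcommand \gs{\mathfrak{s}}
\newcommand \gq{\mathfrak{q}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
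\newtheorem{example}{Example}

\begin{document}

\title[Totally geodesic submanifolds of harmonic manifolds]{Totally geodesic submanifolds of Damek-Ricci spaces and the volume density of harmonic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C25, 53C30, 53C40; Secondary 53C35}
\keywords{harmonic manifold, totally geodesic submanifold, Damek-Ricci space, volume density}

\begin{abstract}
We determine all totally geodesic submanifolds of Damek-Ricci spaces, together with their position in the ambient space. Apart from the standard subgroups and the submanifolds of the symmetric ones, there are two families: a known one, of constant curvature, and a new one, of complex hyperbolic planes, which appears exactly when the centre of the nilradical has dimension at least $8$. We then show that the volume density of any complete, simply connected, non-compact, non-flat harmonic manifold is $2^n\sinh^n(t/2)\cosh^q(t/2)$, up to scaling. It follows that every complete totally geodesic submanifold of finite volume in a complete harmonic manifold is harmonic, and that every compact one is locally symmetric.
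\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

This paper is about totally geodesic submanifolds of harmonic manifolds. A Riemannian manifold is \emph{harmonic} when its volume density in geodesic polar coordinates is a function $\theta(t)$ of the radius alone. The known complete, simply connected examples are the Euclidean spaces, the rank-one symmetric spaces and the Damek-Ricci spaces \cite{DR}. This list contains all the compact examples \cite{Sz} and all the homogeneous ones \cite{Heb}. Berndt, Pr\"ufer and Vanhecke \cite{BPV} raised the question of whether harmonicity passes to totally geodesic submanifolds.

\medskip

Kim, Nikolayevsky and Park answered it for the known examples. Let $S$ be a Damek-Ricci space, with Lie algebra $\gs=\ga\oplus\gv\oplus\gz$ (the notation is explained in Section~\ref{s:pre}). We call a subalgebra $\ga\oplus\gv'\oplus\gz'$, and the corresponding subgroup, \emph{standard} if $\gv'\subset\gv$, $\gz'\subset\gz$, $[\gv',\gv']\subset\gz'$ and $J_{\gz'}\gv'\subset\gv'$. Standard subgroups are totally geodesic \cite{Rou}.

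\begin{theorem*}[{\cite[Theorem~1]{KNP}}]
A connected totally geodesic submanifold of $S$ of dimension at least $2$ is either a domain of a left translate of a standard subgroup, or is locally isometric to a rank-one symmetric space of negative curvature.
\end{theorem*}

In the second alternative only the intrinsic geometry is specified. The position of the submanifold is described in \cite[Proposition~1]{KNP} for constant curvature $-1$, and is left open in the other cases. Totally geodesic focal varieties of certain isoparametric families are studied in \cite{CH}. Our first theorem settles all the cases. It involves two families; here $\Exp$ is the Riemannian exponential map at the identity $e \in S$.

\begin{example} \label{ex:real}
Let $W\in\gv$ be a unit vector and let $\gz_0\subset\gz$ be a subspace such that
\begin{equation}\label{eq:weak}
J_XJ_YW\in J_{\gz}W \quad\text{for all orthogonal } X,Y\in\gz_0 .
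\end{equation}
If $\dim\gz_0=3$, then $\Exp(\br W\oplus J_{\gz_0}W)$ is a totally geodesic $\br H^4$ of curvature $-1$. This family comes from \cite[Example~3]{KNP}, where such submanifolds are found in a non-symmetric space of dimension $15$.
\end{example}

\begin{example} \label{ex:complex}
Let $X_1,\dots,X_8\in\gz$ be orthonormal, $J_i=J_{X_i}$ and $j=J_1J_2$. Let $\gv'\subset\gv$ be an irreducible submodule for $J_1,\dots,J_8$, so that $\dim\gv'=16$. The vectors of $\gv'$ fixed by $J_1J_3J_5$, $J_1J_4J_6$ and $J_2J_3J_6$ form a plane $E_0$. Take $y_1,y_2>0$ with $y_1^2+y_2^2<1$, put $v_i=\sqrt{1-y_i^2}$, and take unit vectors $u_1,u_2\in E_0$ with $\<u_1,u_2\>=y_1y_2/(v_1v_2)$. Let $L$ be the span of
\begin{equation}\label{eq:basis}
\begin{aligned}
T_1&=v_1u_1+y_1X_1, & T_2&=v_2J_5u_2+y_2X_3,\\
T_1'&=v_1ju_1+y_1X_2, & T_2'&=v_2jJ_5u_2+y_2X_4 .
\end{aligned}
\end{equation}
Then $\Exp L$ is a totally geodesic $\bc H^2$ with curvature in $[-1,-\frac14]$.
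\end{example}

\begin{theorem} \label{t:DR}
A complete, connected submanifold $M$ of a Damek-Ricci space $S$, with $\dim M\ge2$, is totally geodesic if and only if one of its left translates is one of the following.
\begin{enumerate}[label=\emph{(\arabic*)},ref=\arabic*]
\item \label{it:std} A standard subgroup.
\item \label{it:sym} A totally geodesic submanifold of a standard subgroup which is a rank-one symmetric space.
\item \label{it:real} A submanifold from Example~\ref{ex:real}, or a totally geodesic hypersurface of it.
\item \label{it:complex} A submanifold from Example~\ref{ex:complex}.
\end{enumerate}
Case~\eqref{it:complex} occurs if and only if $\dim\gz\ge8$, and these submanifolds lie in no left translate of a symmetric standard subgroup.
\end{theorem}

The submanifolds in case~\eqref{it:sym} are listed in \cite{Wol}. Completeness is no restriction: $S$ is an analytic Hadamard manifold, so every connected totally geodesic submanifold is a domain of a complete one. The family in case~\eqref{it:complex} appears to be new.

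\medskip

In the second part of the paper the ambient space is an arbitrary harmonic manifold. Its density $\theta$ is an exponential polynomial \cite{Nik}. In the non-compact, non-flat case, it was not known whether $\theta$ must grow \emph{purely exponentially}, that is, be comparable to some $e^{ht}$ for $t \ge 1$; this is Question~(A) of \cite{KP}. Knieper \cite{Kn} proved it in the absence of focal points. We find $\theta$ without additional assumptions.

\begin{theorem} \label{t:density}
Let $\tM$ be a complete, simply connected, non-compact, non-flat harmonic manifold of dimension $n+1$. After multiplying the metric by a constant,
\[
\theta(t)=2^n\sinh^n(t/2)\cosh^q(t/2) \quad \text{for some integer } 1\le q\le n .
\]
\end{theorem}

This is the formula valid for a Damek-Ricci space with $\dim\gz=q$; we do not determine which pairs $(n,q)$ occur. We use it to prove the following.

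\begin{theorem} \label{t:finite}
Let $M$, $\dim M\ge2$, be a complete, connected, immersed totally geodesic submanifold of a complete harmonic manifold. If $M$ has finite volume, then $M$ is harmonic.
\end{theorem}

By \cite[Section~3]{Kn}, a non-compact, simply connected harmonic manifold of purely exponential growth which has a compact quotient is rank-one symmetric. Together with \cite{Sz} and Theorems~\ref{t:density} and~\ref{t:finite}, this gives the following.

\begin{corollary*}
Every compact harmonic manifold, and more generally every closed, connected, totally geodesic submanifold of a complete harmonic manifold, is flat or locally rank-one symmetric.
\end{corollary*}

We have not been able to remove the volume assumption from Theorem~\ref{t:finite}, so the question of \cite{BPV} remains open in its full generality.

The proof of Theorem~\ref{t:density} builds on several known ideas. The functional equation for $\theta$ goes back to \cite{Nik}, and the continuation of Jacobi tensors into the Siegel half-space to Lempert and Sz\H{o}ke \cite{LS}. The way we extend them further is modelled on Mok's extension of holomorphic isometries \cite{Mok}. Reflection in a focal submanifold is familiar from the compact case \cite{Bes,Sz}; we apply it at an imaginary distance.

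\section{Preliminaries}
\label{s:pre}

\subsection{Damek-Ricci spaces}
\label{ss:DR}

Our reference is \cite[Chapter~4]{BTV}. Let $\gv\ne0$ and $\gz$ be Euclidean spaces and let $Z\mapsto J_Z\in\mathfrak{so}(\gv)$ be a linear map with $J_Z^2=-\|Z\|^2$. On the orthogonal sum $\gs=\ga\oplus\gn$, where $\gn=\gv\oplus\gz$ and $\ga=\br A$, $\|A\|=1$, the nonzero brackets are given by $\<[V,U],Z\>=\<J_ZV,U\>$, $[A,V]=\frac12V$ and $[A,Z]=Z$. In particular $[V,J_ZV]=\|V\|^2Z$. The space $S$ is the simply connected group of $\gs$ with the left-invariant metric. We identify its tangent spaces with $\gs$ by left translations. A standard subgroup is symmetric if and only if it satisfies the \emph{$J^2$-condition}: $J_XJ_YV\in J_{\gz'}V$ for all $V\in\gv'$ and all orthogonal $X,Y\in\gz'$ \cite{CDKR,BTV}. We then also call its Lie algebra symmetric.

The field $A$ is the gradient of $\log a$, where $a:S\to\br_+$ is a homomorphism. Along the geodesic from $e$ with unit velocity $V+Y+sA$ we have \cite[\S4.1.11]{BTV}
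\begin{equation}\label{eq:a}
a=\frac{1-\tau^2}{(1-s\tau)^2+\|Y\|^2\tau^2},\qquad \tau=\tanh\frac t2 .
\end{equation}
Hence the velocity of any geodesic tends to $\pm A$. The eigenvalues of the Jacobi operator $\tR_A$ on $\gn$ are $-\frac14$ and $-1$.

For $T,T'\in\gn$ we always write $T=V+Y$ and $T'=U+X$, with $V,U\in\gv$ and $Y,X\in\gz$. Define $D_T$ by $\tR_TT'=-\frac14(\|T\|^2T'-\<T,T'\>T)-\frac34D_TT'$, and put $J_{X\wedge Y}=J_XJ_Y+\<X,Y\>$. By \cite[\S4.1.8]{BTV},
\begin{equation}\label{eq:D}
\begin{split}
D_TT'={}&\big(J_{[V,U]}V-J_{X\wedge Y}V\big)\\
&+\big([U,J_YV]+\|Y\|^2X-\<T,T'\>Y\big)-\<U,J_YV\>A .
\end{split}
\end{equation}

\subsection{Clifford modules}
\label{ss:Cl}

Let $X,Y\in\gz$ be nonzero and orthogonal, and suppose that the space
\[
\gq=\gq(X,Y,Z)=\{V\in\gv \mid J_XJ_YV=J_ZV\}
\]
is nonzero. Then $Z\perp X,Y$ and $\|Z\|=\|X\|\|Y\|$, and $\gq$ is an eigenspace of the symmetric involution obtained by normalising $J_XJ_YJ_Z$. This involution commutes with $J_X,J_Y,J_Z$ and anticommutes with $J_{X'}$ for $X'\perp X,Y,Z$. So $\ga\oplus\gq\oplus\Span(X,Y,Z)$ is a symmetric standard subalgebra; we call it \emph{quaternionic}. Similarly, if $\dim\gz'=7$ and $\gv'$ is an $8$-dimensional $\Cl(\gz')$-submodule of $\gv$, then the volume element of $\Cl(\gz')$ is scalar on $\gv'$, and so $\ga\oplus\gv'\oplus\gz'$ is standard. It is the algebra of $\mathbb{O}H^2$.

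The next fact is essentially contained in \cite[Lemma~3]{KNP}. We give a short proof.

\begin{lemma}\label{l:weak}
If \eqref{eq:weak} holds and $\dim\gz_0\ne3$, then $W$ and $\gz_0$ lie in a symmetric standard subalgebra.
\end{lemma}
\begin{proof}
If $\gz_0\subset\br X$, take $\Span(A,W,J_XW,X)$. If $\dim\gz_0=2$, take a quaternionic subalgebra. Let $\dim\gz_0\ge4$, let $X_1,\dots,X_4\in\gz_0$ be orthonormal, and write $J_1J_2W=J_ZW$ and $J_3J_4W=J_{Z'}W$. Modulo $J_{\gz_0}W$, the vector $J_1J_2J_3J_4W=J_3J_4J_1J_2W$ equals both $J_{Z'}J_ZW$ and $J_ZJ_{Z'}W$. So it lies in $\br W+J_{\gz_0}W$. Applying $J_4$ we see that $J_1J_2J_3W$ lies in the span $\gv'$ of $W$, $J_{\gz_0}W$ and $J_{\gz_0}J_{\gz_0}W$. Thus $\gv'=\Cl(\gz_0)W$.

By \eqref{eq:weak}, $\gv'=\br W\oplus J_{\gz'}W$ for some $\gz'\supset\gz_0$. For $Z\in\gz'$, the operator $J_Z$ commutes with a product of elements of $J_{\gz_0}$ up to sign and shorter products, and so it preserves $\gv'$. Hence $\gv'$ is a $\Cl(\gz')$-module of dimension $\dim\gz'+1\ge5$, which forces $\dim\gz'=7$.
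\end{proof}

Now let $X_1,\dots,X_6\in\gz$ be orthonormal, with orthogonal complement $\gz_*$, and let $j=J_1J_2$. The symmetric involutions
\[
\iota_1=J_1J_3J_5,\qquad \iota_2=J_1J_4J_6,\qquad \iota_3=J_2J_3J_6
\]
commute. Let $E$ be their common fixed space. The operators $J_1,\dots,J_6,j$ change the triple of their eigenvalues by the signs
\[
({+}{+}{-}),\ ({-}{-}{+}),\ ({+}{-}{+}),\ ({-}{+}{-}),\ ({+}{-}{-}),\ ({-}{+}{+}),\ ({-}{-}{-}),
\]
respectively, and $J_X$ with $X\in\gz_*$ changes it as $j$ does. So we have an orthogonal decomposition $\gv=E\oplus J_1E\oplus\dots\oplus J_6E\oplus jE$. The bracket of two different summands lies in one $\br X_i$ or in $\gz_*$, according to the signs. On $E$ we have
\begin{equation}\label{eq:table}
J_3J_1=J_2J_4=J_5,\qquad J_4J_1=J_3J_2=J_6,\qquad J_3J_4=J_6J_5=j .
\end{equation}
For $X\in\gz_*$ we have $J_X=j\sigma_X$ on $E$, where $\sigma_X$ is a symmetric operator on $E$ with $\sigma_X^2=\|X\|^2$.

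\subsection{Totally geodesic submanifolds}
\label{ss:tg}

Let $\xi$ be the right-invariant Killing field on $S$ with the value $W+Z+sA$ at $e$. By the Koszul formula, for $T,T'\in\gn$ the form $2\<\nabla_T\xi,T'\>$ equals, up to an overall sign, $\<W,J_XV-J_YU\>+\<Z,[V,U]\>$.

The tangential part of $\xi$ along a totally geodesic submanifold is a Killing field. So if $L\subset\gn$ is tangent to a totally geodesic complex hyperbolic space, then on $L$
\begin{equation}\label{eq:11}
[V,U] \text{ and } J_XV-J_YU \text{ are unchanged by } (T,T')\mapsto(iT,iT').
\end{equation}
There is a converse.

\begin{lemma}\label{l:crit}
Let $M_0$ be a real or complex hyperbolic space, and identify a subspace $L\subset\gn$ isometrically with $T_oM_0$. Suppose that every plane in $L$ tangent to a totally geodesic surface of $M_0$ is tangent to a totally geodesic surface of $S$ of the same constant curvature. In the complex case, suppose also that \eqref{eq:11} holds. Then $\Exp L$ is totally geodesic and isometric to $M_0$.
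\end{lemma}
\begin{proof}
Take a geodesic from $e$ with velocity $T\in L$. By the assumption on planes, the parallel translate of $L$ along it is invariant under the Jacobi operator, and the restriction is the Jacobi operator of $M_0$. So $\Exp L$ is isometric to $M_0$, and its tangent spaces are these parallel translates. The tangential part $\xi^\top$ of a right-invariant field $\xi$ is therefore a Jacobi field of $M_0$ along each radial geodesic.

The form $\<\nabla_T\xi,T'\>$ on $L$ belongs to the isotropy algebra of $M_0$. Hence $\xi^\top$ is the Killing field of $M_0$ with the same $1$-jet at $o$. Comparing the Killing equations for $\xi$ and $\xi^\top$, we find that the second fundamental form is orthogonal to $\xi$. The fields $\xi$ span $TS$, so that form is zero.
\end{proof}

\section{Totally geodesic submanifolds of Damek-Ricci spaces}
\label{s:DR}

Let $L\subset\gn$ be $\tR$-invariant. By \eqref{eq:D}, $\<U,J_YV\>=0$ on $L$. Hence the trilinear form $c(T,T',T'')=\<Y,[U,V'']\>$, where $V''$ is the $\gv$-component of $T''$, is totally skew-symmetric on $L$. For vectors $T_i\in L$ we write $T_i=V_i+Y_i$, $v_i=\|V_i\|$ and $y_i=\|Y_i\|$.

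Suppose that $T_i,T_j$ span an $\tR$-invariant plane of curvature $-\frac14$, and that $T_i\perp T_j$ and $Y_i\perp Y_j$. Then $D_{T_i}T_j=D_{T_j}T_i=0$, and \eqref{eq:D} gives
\begin{equation}\label{eq:R}
J_{Y_j}J_{Y_i}=J_{[V_i,V_j]}\ \text{ on $V_i$ and $V_j$},\qquad [V_j,J_{Y_i}V_i]=-y_i^2Y_j .
\end{equation}
If $y_iy_j\ne0$, it follows that $V_i,V_j\ne0$ and $\|[V_i,V_j]\|=y_iy_j$. If $y_iy_j=0$, then $[V_i,V_j]=0$.

Suppose next that orthonormal vectors $T,T'$ span an $\tR$-invariant plane of curvature $-1$. Then $D_TT'=T'$, so $[U,J_YV]=\|V\|^2X$. Hence $\<J_XU,J_YV\>=\|V\|^2\|X\|^2$, and by symmetry this also equals $\|U\|^2\|Y\|^2$. We obtain $\|X\|=\|Y\|$, $\|U\|=\|V\|$ and $J_XU=J_YV$. As this holds for every orthonormal basis of the plane, $X\perp Y$ and $U\perp V$. Together with the $\gv$-component of \eqref{eq:D} this gives
\begin{equation}\label{eq:C}
J_XU=J_YV,\qquad J_XJ_YV=-\|Y\|^2U,\qquad J_{[V,U]}V=\|V\|^2U .
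\end{equation}
In particular, $\|[V,U]\|=\|V\|^2$.

\begin{lemma}\label{l:three}
Let orthonormal vectors $T_1,T_2,T_3\in\gn$ span an $\tR$-invariant subspace of constant curvature $-\frac14$. Suppose that $Y_1,Y_2,Y_3$ are orthogonal and $y_1y_2\ne0$, and put $Z=[V_1,V_2]$. Then $Y_3\in\br Z$ and $V_1,V_2,V_3\in\gq=\gq(Y_2,Y_1,Z)$.
\end{lemma}
\begin{proof}
By \eqref{eq:R}, $V_1,V_2\in\gq$. The operator $\Omega(T,T')=J_{X\wedge Y}-J_{[V,U]}$ is skew-symmetric in $T,T'$, and $\Omega(T,T')V=0$ on our subspace by \eqref{eq:D}. So $\Omega(T,T')V''$ is totally skew-symmetric, and
\[
\Theta:=\Omega(T_1,T_2)V_3=\Omega(T_2,T_3)V_1=J_{Y_3}J_{Y_2}V_1-J_{[V_2,V_3]}V_1 .
\]
The last two vectors have the same length, so $\frac12\|\Theta\|^2=\<\Theta,J_{Y_3}J_{Y_2}V_1\>$. The skew-symmetric operator $\Omega(T_1,T_2)$ vanishes on $\gq$ and equals $2J_{Y_2}J_{Y_1}$ on $\gq^\perp$. Let $X$ be the component of $Y_3$ orthogonal to $Z$. The $\gq^\perp$-component of $J_{Y_3}J_{Y_2}V_1$ is $J_XJ_{Y_2}V_1$. Hence by \eqref{eq:R},
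\[
\tfrac12\|\Theta\|^2=-2\<V_3,J_{Y_2}J_{Y_1}J_XJ_{Y_2}V_1\>=2y_2^2\<X,[V_3,J_{Y_1}V_1]\>=-2y_1^2y_2^2\|X\|^2 .
\]
So $X=0$ and $\Theta=0$, and the latter means that $V_3\in\gq$.
\end{proof}

\begin{proposition}\label{p:const}
Let $L\subset\gn$, $\dim L\ge2$, be $\tR$-invariant and of constant curvature $-\frac14$ or $-1$. Then either $L$ lies in a symmetric standard subalgebra, or
\begin{equation}\label{eq:exc}
L=\br W\oplus J_{\gz_0}W\quad\text{or}\quad L=\{yX+vJ_XW\mid X\in\gz_0\},
\end{equation}
where $W$ and $\gz_0$ satisfy \eqref{eq:weak}, $\dim\gz_0=3$, and $y,v>0$, $y^2+v^2=1$.
\end{proposition}
\begin{proof}
Let the curvature be $-\frac14$. Take an orthonormal basis $T_i$ for $L$ with the $Y_i$ orthogonal and $y_1\ge y_2\ge\dots$. If $y_2\ne0$, then $L$ lies in a quaternionic subalgebra, by \eqref{eq:R} and Lemma~\ref{l:three}.

If $y_2=0$, then all $[V_i,V_j]$ vanish. The equations $D_{T_1}T_j=D_{T_1+T_i}T_j=0$ give $[V_j,J_{Y_1}V_i]\in\br Y_1$ for $j\ge2$ and all $i$. For $X\perp Y_1$, the number $\<[V_j,J_{Y_1}V_i],X\>$ is skew-symmetric in $i,j$, so it vanishes for all $i,j$. Also $\<[J_{Y_1}V_i,J_{Y_1}V_j],X\>=-y_1^2\<[V_i,V_j],X\>=0$. So $A$, $Y_1$ and the vectors $V_i$, $J_{Y_1}V_i$ span a standard subalgebra. It is symmetric, as $\dim\gz'\le1$.

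Let the curvature be $-1$. Then $y=\|Y\|$ and $v=\|V\|$ are the same for all unit vectors $T\in L$. If $y=1$, then $L\subset\ga\oplus\gz$. If $y=0$, take a unit vector $W\in L$; by \eqref{eq:C}, $L=\br W\oplus J_{\gz_0}W$ with $\gz_0=[W,L]$. If $0<y<1$, then by \eqref{eq:C} the quadratic map $T\mapsto J_YV$ takes equal values at any two orthonormal vectors. So it equals $-yv\|T\|^2W$ for a unit vector $W$, and $L=\{yX+vJ_XW\mid X\in\gz_0\}$, where $\gz_0$ is the projection of $L$ to $\gz$.

In the last two cases, for orthonormal $X,Y\in\gz_0$ the last equation of \eqref{eq:C} gives $J_XW=J_ZJ_YW$ for some $Z$. As $J_XW\perp W$, we have $Z\perp Y$, and so $J_YJ_XW=J_ZW$. This is \eqref{eq:weak}, and it remains to apply Lemma~\ref{l:weak}.
\end{proof}

In a symmetric space, every subspace invariant under the curvature tensor is tangent to a totally geodesic submanifold. So by Proposition~\ref{p:const},
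\begin{equation}\label{eq:planes}
\parbox{0.8\textwidth}{every $\tR$-invariant plane in $\gn$ of curvature $-\frac14$ or $-1$ is tangent to a totally geodesic surface of that constant curvature.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:DR}]
We first prove the ``only if'' part. We can assume that $M=\Exp L$. If $A\in L$, then $M$ is a standard subgroup \cite[Lemma~2]{KNP}. Otherwise, by \eqref{eq:a}, the function $a$ tends to zero at infinity on $M$, and so it attains a maximum. Translating that point to $e$ we get $L\subset\gn$.

By the theorem from \cite{KNP} quoted in Section~\ref{s:intro}, $M$ is rank-one symmetric. The eigenvalues of its Jacobi operator are constant along a geodesic. As the velocity tends to $\pm A$, they belong to $\{-\frac14,-1\}$.

Suppose that $M$ has constant curvature. By Proposition~\ref{p:const}, we are in case~\eqref{it:sym}, or $L$ is as in \eqref{eq:exc}. The first subspace in \eqref{eq:exc} is that of Example~\ref{ex:real}. For the second one, choose $t$ so that the velocity of $\Exp(tW)$ is $vW+yA$. For a unit vector $X\in\gz_0$, the surface $\Exp\Span(W,J_XW)$ is a complex line in the standard subgroup $\bc H^2$ with the algebra $\Span(A,W,J_XW,X)$. Its tangent plane at $\Exp(tW)$ contains the $(-1)$-eigenvector of $\tR_{vW+yA}$ in that algebra, which is $yX+vJ_XW$ \cite[\S4.2]{BTV}. So $L$ is a hyperplane in a tangent space of the submanifold from Example~\ref{ex:real}, and we are in case~\eqref{it:real}.

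\smallskip

From now on $M=\mathbb{F}H^k$, where $k\ge2$ and $d=\dim\mathbb{F}\in\{2,4,8\}$. By a \emph{line} we mean an $\mathbb{F}$-line in $L$, that is, the span of a unit vector and its $(-1)$-eigenspace. We use two standard facts. Unit vectors $T_1,\dots,T_l$ from mutually orthogonal lines span an $\tR$-invariant subspace of curvature $-\frac14$. Moreover, for any unit vector $T_1'\perp T_1$ in the line of $T_1$, they are tangent to a totally geodesic $\bc H^l\subset M$ in which $T_1'=iT_1$. In such a $\bc H^l$ we write $iT=V'+Y'$.

By \eqref{eq:11} and skew-symmetry, the form $c$ on $T_e\bc H^l$ is unchanged when any two arguments are multiplied by $i$. So $c(T,T',T'')=c(iT,iT',T'')=-c(iT,T',iT'')=-c(T,T',T'')$. Therefore
\begin{equation}\label{eq:c}
c(T,T',T'')=0 \quad\text{if $T',T''$ lie in a line orthogonal to $T$.}
\end{equation}

The quadratic form $\|Y\|^2$ is scalar on each line. So the line of an eigenvector with the largest eigenvalue lies in the eigenspace. Passing to the orthogonal complement and repeating, we decompose $L$ into orthogonal lines $L_1,\dots,L_k$ with orthogonal projections to $\gz$, such that $\|Y\|=y_i$ for unit $T\in L_i$, and $y_1\ge\dots\ge y_k$.

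Suppose that unit vectors $T$ and $W$ lie in two different $L_i$'s, that $W\in\gv$, and that both are tangent to a $\bc H^l$ as above. Put $W'=iW$. Then
\begin{equation}\label{eq:TW}
[V,V']=\|V\|^2[W,W'],\qquad J_YJ_{Y'}W=\|Y\|^2W' .
\end{equation}
To see this, apply \eqref{eq:C} to the unit vector $\alpha T+\beta W$ and its image under $i$. The second equation of \eqref{eq:C} gives the second claim. The mixed brackets vanish by \eqref{eq:R}, so the third one gives $\|\alpha^2[V,V']+\beta^2[W,W']\|=\alpha^2\|V\|^2+\beta^2$. This is an equality in the triangle inequality, and the first claim follows.

\smallskip

\emph{Case 1: $y_1=0$.} Then $L\subset\gv$. By \eqref{eq:TW}, the space $\gz'=[V,L_i]$ is the same for all $i$ and all unit $V\in L_i$, and by \eqref{eq:C}, $L_i=\br V\oplus J_{\gz'}V$. As $[L_i,L_j]=0$ for $i\ne j$, the subspace $\ga\oplus L\oplus\gz'$ is a standard subalgebra. For every unit $V\in L$, the space $J_{\gz'}V$ has dimension $d-1$ and consists of $(-1)$-eigenvectors of $\tR_V$. So $\br V\oplus J_{\gz'}V$ is the line of $V$. Hence lines are $J_{\gz'}$-invariant, which is the $J^2$-condition. We are in case~\eqref{it:sym}.

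\smallskip

\emph{Case 2: $y_1>0=y_2$.} Fix orthonormal $T_1,T_1'\in L_1$. For a unit vector $W\in L_2\cup\dots\cup L_k$ put $I(W)=[W,W']$. By \eqref{eq:C} and \eqref{eq:TW}, $W\in\gq(Y_1,Y_1',y_1^2I(W))$, and this relation determines $I(W)$.

If $V_1\ne0$ or $k\ge3$, then $I=I(W)$ does not depend on $W$, by the first equation of \eqref{eq:TW}. The same is clearly true if $d=k=2$. Under any of these assumptions, $L_2,\dots,L_k$ lie in one space $\gq$, and so do $V_1$ and $V_1'$, by \eqref{eq:C} and \eqref{eq:TW}. Then $[L_2,L_2]\subset\Span(Y_1,Y_1',I)$, and so $[L_2,L_2]\subset\br I$ by \eqref{eq:c}. As $\dim[W,L_2]=d-1$, we get $d=2$, and $L$ lies in a quaternionic subalgebra.

It remains to consider $k=2$, $d\ge4$ and $L_1\subset\gz$. By \eqref{eq:TW}, a unit vector $W\in L_2$ and $\gz_0=L_1$ satisfy \eqref{eq:weak}, and $L_2$ is spanned by $W$ and the vectors $J_{Y_1}J_{Y_1'}W$. By Lemma~\ref{l:weak} we are again in case~\eqref{it:sym}.

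\smallskip

\emph{Case 3: $y_2>0$.} The bilinear map $Z(T_1,T_2)=[V_1,V_2]$ on $L_1\times L_2$ has constant length $y_1y_2$ on pairs of unit vectors. By \eqref{eq:c}, its values are orthogonal to the projection of $L_1\oplus L_2$ to $\gz$.

Suppose $k\ge3$. By Lemma~\ref{l:three}, $Y_3\in\br Z(T_1,T_2)$ for all $T_3\in L_3$ and all unit $T_1,T_2$. As $Z(T_1,\cdot)$ is injective, $y_3=0$. By the same lemma, $L_3\subset\gq(Y_2,Y_1,Z(T_1,T_2))$. By \eqref{eq:c}, the nonzero space $[L_3,L_3]$ then lies in every $\br Z(T_1,T_2)$, a contradiction. So $k=2$.

Suppose $d\ge4$. Choose orthonormal pairs $T_1,T_1'\in L_1$ and $T_2,T_2'\in L_2$ with $Z'=Z(T_1',T_2')$ orthogonal to $Z=Z(T_1,T_2)$. The invertible operators $J_{Y_1}J_{Y_2}J_Z$ and $J_{Y_1'}J_{Y_2'}J_{Z'}$ anticommute. By \eqref{eq:R}, $V_1$ is an eigenvector of the first one, and $V_1'$ of the second one. But $V_1$ is a multiple of $J_{Y_1}J_{Y_1'}V_1'$ by \eqref{eq:C}, and $J_{Y_1}J_{Y_1'}$ anticommutes with the second operator. So $V_1$ is an eigenvector of both, a contradiction.

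Thus $M=\bc H^2$. Take unit vectors $T_1\in L_1$ and $T_2\in L_2$. Using \eqref{eq:11}, define orthonormal vectors $X_1,\dots,X_6$ by
\begin{gather*}
Y_1=y_1X_1,\quad Y_1'=y_1X_2,\quad Y_2=y_2X_3,\quad Y_2'=y_2X_4,\\
[V_1,V_2]=y_1y_2X_5,\qquad [V_1,V_2']=-[V_1',V_2]=y_1y_2X_6 .
\end{gather*}
In the notation of Section~\ref{ss:Cl}, equations \eqref{eq:R} say that $\iota_1=1$ on $V_1,V_2$, that $\iota_2=1$ on $V_1,V_2'$, and that $\iota_3=-1$ on $V_1',V_2$. By \eqref{eq:C}, $V_1'=jV_1$ and $V_2'=J_3J_4V_2$, and both $j$ and $J_3J_4$ anticommute with all the $\iota_s$. So $V_1=v_1u_1$ and $V_2=v_2J_5u_2$ for some unit vectors $u_1,u_2\in E$, and $V_2'=jV_2$ by \eqref{eq:table}. Hence $L$ has the basis \eqref{eq:basis}. Computing $[V_1,V_2]$ we find
\[
\kappa:=\<u_1,u_2\>=y_1y_2/(v_1v_2)\in(0,1].
\]

The unit vectors $I_1=[u_1,ju_1]$ and $I_2=[J_5u_2,jJ_5u_2]$ lie in $\gz_*$. By \eqref{eq:C}, $\sigma_{I_1}u_1=u_1$ and $\sigma_{I_2}u_2=-u_2$. For $V=\alpha u_1+\beta J_5u_2$ we have
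\[
[V,jV]=\alpha^2I_1+\beta^2I_2+2\alpha\beta\kappa X_6 ,
\]
and this vector has length $\alpha^2+\beta^2$ by \eqref{eq:C}. So $\<I_1,I_2\>=1-2\kappa^2$.

If $\kappa=1$, then $u_2=u_1$ and $I_2=-I_1$. The vector $u_1$ generates an $8$-dimensional module over $\Cl(\Span(X_1,\dots,X_6,I_1))$, so $M$ lies in a standard subgroup $\mathbb{O}H^2$.

Let $\kappa<1$, that is, $y_1^2+y_2^2<1$. Then $I_1$ and $I_2$ are linearly independent. Write $u_1=\kappa u_2+\sqrt{1-\kappa^2}f$, where $f\perp u_2$ is a unit vector. We have
\[
1-2\kappa^2=\<\sigma_{I_1}u_1,\sigma_{I_2}u_1\>=-\kappa^2+(1-\kappa^2)\<\sigma_{I_2}f,f\>,
\]
so $\sigma_{I_2}f=f$. Thus $\sigma_{I_2}$ preserves the plane $E_0=\Span(u_1,u_2)$, and in the same way so does $\sigma_{I_1}$. Let $X_7,X_8$ be an orthonormal basis for $\Span(I_1,I_2)$. Then $E_0\oplus J_1E_0\oplus\dots\oplus J_6E_0\oplus jE_0$ is a $16$-dimensional module for $J_1,\dots,J_8$, and we are in case~\eqref{it:complex}.

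\smallskip

We now prove the ``if'' part. Only the two examples need attention.

In Example~\ref{ex:real}, any plane of $L$ lies in $\br W\oplus J_{\gz_2}W$ for some plane $\gz_2\subset\gz_0$, and hence in a quaternionic line of a quaternionic subalgebra. So it is tangent to a totally geodesic surface of curvature $-1$, and Lemma~\ref{l:crit} applies.

In Example~\ref{ex:complex}, define the complex structure on $L$ by $iT_1=T_1'$ and $iT_2=T_2'$. The elements
\[
g_1=\exp\tfrac\varphi2(J_1J_2-J_5J_6),\qquad g_2=\exp\tfrac\varphi2(J_3J_4+J_5J_6)
\]
of $\mathrm{Spin}(\gz)$ act on $\gs$ by orthogonal automorphisms. By \eqref{eq:table}, $g_s$ multiplies $T_s$ and $T_s'$ by $e^{i\varphi}$ and fixes the other two basis vectors. The product $g_1g_2$ acts on $L$ as $e^{i\varphi}$. It fixes $J_1E\oplus\dots\oplus J_4E$ and $\Span(X_5,X_6)\oplus\gz_*$ pointwise, and the maps in \eqref{eq:11} take values in these spaces. So \eqref{eq:11} holds.

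We claim that
\begin{equation}\label{eq:CH2}
D_TT'=\<T',iT\>\,iT\qquad\text{for all }T,T'\in L .
\end{equation}
Acting by $g_1$ and $g_2$, we can take $T=\alpha T_1+\beta T_2$ with $\alpha^2+\beta^2=1$; then $iT=jV+Y'$. The operators $\sigma_X$, $X\in\Span(X_7,X_8)$, give all the traceless symmetric operators on $E_0$. So there are unit vectors $I_1,I_2\in\Span(X_7,X_8)$ with $\sigma_{I_1}u_1=u_1$ and $\sigma_{I_2}u_2=-u_2$. Then $[u_1,ju_1]=I_1$ and $[J_5u_2,jJ_5u_2]=I_2$. With $\kappa=\<u_1,u_2\>$, equations \eqref{eq:table} give
\begin{align*}
J_{I_1}V&=j\big(\alpha v_1u_1+\beta v_2J_5(u_2-2\kappa u_1)\big), & J_6V&=j(\beta v_2u_2+\alpha v_1J_5u_1),\\
J_{I_2}V&=j\big(\alpha v_1(u_1-2\kappa u_2)+\beta v_2J_5u_2\big), & J_YV&=J_1f_1+J_3f_2,
\end{align*}
where $f_1=\alpha^2y_1v_1u_1-\beta^2y_2v_2u_2$ and $f_2=\alpha\beta(y_2v_1u_1+y_1v_2u_2)$. As $\kappa v_1v_2=y_1y_2$, we have
\begin{align*}
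v_1\<u_1,f_1\>&=y_1(\alpha^2-\|Y\|^2), & v_1\<u_1,f_2\>&=\alpha\beta y_2,\\
v_2\<u_2,f_1\>&=y_2(\|Y\|^2-\beta^2), & v_2\<u_2,f_2\>&=\alpha\beta y_1 .
\end{align*}
Substitution gives $\<U,J_YV\>=0$ and the following values.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
T' & T_1 & T_1' & T_2'\\ \hline
{[V,U]} & -\beta y_1y_2X_5 & \alpha v_1^2I_1+\beta y_1y_2X_6 & \alpha y_1y_2X_6+\beta v_2^2I_2\\
J_{X\wedge Y}V & -\beta y_1y_2J_5V & -y_1j(f_1+J_5f_2) & -y_2j(f_2-J_5f_1)\\
J_{[V,U]}V-J_{X\wedge Y}V & 0 & \alpha jV & \beta jV\\
{[U,J_YV]+\|Y\|^2X} & \alpha Y & \alpha Y' & \beta Y'
\end{array}
\]
By \eqref{eq:D}, $D_TT_1=0$, $D_TT_1'=\alpha\, iT$ and $D_TT_2'=\beta\, iT$. As $D_TT=0$, we also get $D_TT_2=0$ for $\beta\ne0$, and hence for all $\beta$. This proves \eqref{eq:CH2}.

So $L$ is $\tR$-invariant and carries the curvature tensor of $\bc H^2$. By \eqref{eq:planes} and Lemma~\ref{l:crit}, $\Exp L$ is a totally geodesic $\bc H^2$.

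Finally, $I_1$ and $I_2$ are linearly independent, as $0<\kappa<1$. So a standard subalgebra containing $L$ has $\gv'\ne0$ and contains $X_1,\dots,X_8$. It is not symmetric, because the $J^2$-condition with $\gv'\ne0$ forces $\dim\gz'\le7$.
\end{proof}

\section{The volume density of a harmonic manifold}
\label{s:density}

Let $\tM$ be a complete, simply connected, non-compact harmonic manifold of dimension $n+1$. It is real analytic and has no conjugate points \cite[Chapter~6]{Bes}. By \cite{Nik}, $\theta$ is an exponential polynomial, and so an entire function of exponential type. It satisfies $\theta(-t)=(-1)^n\theta(t)$, and its only real zero is $0$, of order $n$. Define $r\in(0,\infty]$ by letting $2r$ be the smallest $y>0$ with $\theta(iy)=0$.

For a unit speed geodesic, let $\mathcal{J}$ be the complexification of the space of normal Jacobi fields. It carries the symplectic form $\omega(\xi,\eta)=\<\xi',\eta\>-\<\xi,\eta'\>$ and the Hermitian form $h(\xi,\eta)=-i\omega(\xi,\bar\eta)$. The fields vanishing at $t$ form a Lagrangian subspace $\Lambda(t)$. Let $p(t)\in\bigwedge^n\mathcal{J}$ be the exterior product of the fields in $\Lambda(t)$ whose derivatives at $t$ form a fixed parallel orthonormal frame. Then $p(t)$ lies in the cone $\mathcal{C}$ over the Lagrangian Grassmannian.

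On $\bigwedge^n\mathcal{J}$, the form $\omega$ induces the bilinear form $(\wedge\xi_i,\wedge\eta_j)=\det\omega(\xi_i,\eta_j)$, and $h$ induces the Hermitian form $H(p,p')=(-i)^n(p,\overline{p'})$. Harmonicity says that $(p(t),p(s))=\theta(t-s)$. So for any analytic continuations of $p$ from the real axis,
\begin{equation}\label{eq:fun}
\big(p(t),\overline{p(s)}\big)=\theta(t-\bar s).
\end{equation}
Just above the real axis $h$ is positive definite on $\Lambda(t)$, and just below it is negative definite. By \eqref{eq:fun} with $s=t$, it cannot degenerate while $0<|\Im t|<r$. Hence
\begin{equation}\label{eq:pos}
\parbox{0.8\textwidth}{$\pm h$ is positive definite on $\Lambda(t)$ whenever $p$ is continued from the real axis along a path in the strip $0<\pm\Im t<r$.}
\end{equation}

Let $\mathcal{W}$ be the complex span of the vectors $p(s)$, $s\in\br$. By analyticity it has a basis $p(s_1),\dots,p(s_N)$, with the $s_l$ real and as small as we wish. For $t\in\bc$ consider the algebraic system
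\begin{equation}\label{eq:system}
p\in\mathcal{C}\cap\mathcal{W},\qquad (p,p(s_l))=\theta(t-s_l),\quad l=1,\dots,N .
\end{equation}

\begin{lemma}\label{l:isolated}
For small $t$ with $\Im t>0$, the vector $p(t)$ is an isolated solution of \eqref{eq:system}.
\end{lemma}
\begin{proof}
Otherwise there is a holomorphic arc of solutions $p(t)+\varepsilon^m\dot p+\dots$ with $\dot p\ne0$. The vector $\dot p$ is tangent to $\mathcal{C}$ at $p(t)$ and lies in $\mathcal{W}$, and $(\dot p,\mathcal{W})=0$. As $\mathcal{W}$ is closed under conjugation, $H(\dot p,p(t))=H(\dot p,\dot p)=0$.

Take an $h$-orthonormal basis $\xi_a$ for $\Lambda(t)$. The vectors $\bar\xi_b$ are $h$-orthogonal to it, and $h(\bar\xi_a,\bar\xi_b)=-\delta_{ab}$. A tangent vector to $\mathcal{C}$ which is $H$-orthogonal to $p(t)$ is a combination of the products obtained from $\wedge\xi_a$ by replacing one $\xi_a$ with one $\bar\xi_b$. The form $H$ is negative definite on their span. So $\dot p=0$, a contradiction.
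\end{proof}

Fix a point of $\tM$ and use geodesic polar coordinates $(v,t)$ centred at it.

\begin{lemma}\label{l:extend}
There are a unit vector $v_0$, a closed discrete set $\Sigma_0\subset\bc$ and a real number $t_*>0$ outside $\Sigma_0$ with the following properties. For the geodesic $\gamma$ with initial velocity $v_0$, the germ of $p$ at $t_*$ continues along every path in $\bc\setminus\Sigma_0$. For every simple arc in $\bc\setminus\Sigma_0$ through $t_*$, the metric of $\tM$ extends from a neighbourhood of $(v_0,t_*)$ to a non-degenerate holomorphic metric on a complex neighbourhood of the product of $\{v_0\}$ and that arc.
\end{lemma}
\begin{proof}
Identify the spaces $\mathcal{J}$ for nearby $v$ by the initial data at $t=0$ in an analytic orthonormal frame. Take a real unit vector at which $\dim\mathcal{W}$ is maximal, and a small ball $\mathcal{U}$ around it in the complex unit sphere. The vectors $p_v(s_l)$ extend holomorphically to $v\in\mathcal{U}$ and remain independent. By the identity theorem, $p_v(t)$ solves \eqref{eq:system} for $v\in\mathcal{U}$ and small $t$.

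After homogenising, \eqref{eq:system} defines an analytic subset of $\mathcal{U}\times\bc\times\mathbb{P}(\bigwedge^n\mathcal{J}\oplus\bc)$. Let $\mathcal{Z}$ be an irreducible component containing the graph of $p_v(t)$. By Lemma~\ref{l:isolated}, $\dim\mathcal{Z}=n+1$. The projection $\mathcal{Z}\to\mathcal{U}\times\bc$ is proper and its image contains an open set. So there is a nowhere dense analytic set $\Sigma\subset\mathcal{U}\times\bc$ over whose complement $\mathcal{Z}$ is a finite unbranched covering and avoids the hyperplane at infinity. The germ $p_v(t)$ continues along all paths in that complement.

Let $\mathcal{A}$ and $\mathcal{B}$ be the Jacobi tensors with $\mathcal{A}(0)=\mathcal{B}'(0)=0$ and $\mathcal{A}'(0)=\mathcal{B}(0)=\mathrm{id}$. The symmetric matrix $\mathcal{S}=\mathcal{B}^{-1}\mathcal{A}$ represents $\Lambda(t)$ in an affine chart, so it is a rational function of $p$. We have $\mathcal{S}'=(\mathcal{B}^\top\mathcal{B})^{-1}$. The metric is $dt^2+g_t$, where the matrix of $g_t$ is $\mathcal{A}^\top\mathcal{A}=\mathcal{S}(\mathcal{S}')^{-1}\mathcal{S}$, with determinant $\theta^2$. Its entries are meromorphic on $\mathcal{Z}$. We add to $\Sigma$ the projection of their poles and the set $\{\theta(t)=0\}$.

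The real points of $\mathcal{U}$ lie in no proper analytic subset. So there is a real $v_0$ with $\{v_0\}\times\bc\not\subset\Sigma$. Take $\Sigma_0=\{t\mid(v_0,t)\in\Sigma\}$ and a small $t_*>0$ outside it.
\end{proof}

\begin{lemma}\label{l:reflect}
The function $\theta$ has no zeros $z$ with $0<\Im z<2r$. If $\theta(z)=0$ and $\Im z=2r$, then the order $m$ of this zero is at most $n$, and $\theta(z+\rho)=(-1)^m\theta(z-\rho)$ for all $\rho$.
\end{lemma}
\begin{proof}
If $0<\Im z<2r$, write $z=t-\bar s$, where $t,s\notin\Sigma_0$ lie in the strip $0<\Im t<r$. By \eqref{eq:pos}, $\Lambda(t)\cap\overline{\Lambda(s)}=0$. So $\theta(z)\ne0$ by \eqref{eq:fun}.

Let $\theta(z)=0$ and $\Im z=2r$. Write $z=t_1-t_2$, where $t_1,t_2\notin\Sigma_0$, $\Im t_1=r$ and $\Im t_2=-r$. Join $t_2$ to $t_1$ through $t_*$ by an arc in $\bc\setminus\Sigma_0$ along which $\Im t$ increases. Lemma~\ref{l:extend} gives a holomorphic Riemannian manifold in which $\gamma$ is defined near this arc.

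Parametrise the complex unit speed geodesics close to $\gamma$ by their velocities at time $t_*$. A holomorphic identity which holds for the real ones then holds for all. In particular, along each of them the Jacobi tensor vanishing at $t_2$ has determinant $\theta(t-t_2)$. Put
\[
K=\Lambda(t_1)\cap\Lambda(t_2)\ne0,\qquad K'=\{\xi'(t_1)\mid\xi\in K\}.
\]

We first show that for real geodesics, the complex bilinear metric is non-degenerate on $K'$. By \eqref{eq:pos}, $h\ge0$ on $\Lambda(t_1)$ and $h\le0$ on $\Lambda(t_2)$. So $K$ lies in the null spaces of both restrictions, which are $\Lambda(t_s)\cap\overline{\Lambda(t_s)}$, $s=1,2$. Hence $\overline K=K$.

Choose real symplectic coordinates in which $\Lambda(t)=\{(\hat{\mathcal{S}}(t)\zeta,\zeta)\}$ near $t_1$, with $\hat{\mathcal{S}}$ holomorphic and symmetric, and $h=2\<(\Im\hat{\mathcal{S}})\zeta,\bar\zeta\>$. For a nonzero real $\xi=(\hat{\mathcal{S}}(t_1)\zeta,\zeta)\in K$, put $\mu(t)=\<\hat{\mathcal{S}}(t)\zeta,\zeta\>$. Then $\mu(t_1)$ is real, and $\Im\mu>0$ in a half-disc below $t_1$. This forces $\mu'(t_1)$ to be real and negative. On the other hand, the field $\xi_t=(\hat{\mathcal{S}}(t)\zeta,\zeta)$ vanishes at $t$, so $(\partial_t\xi_t)(t)=-\xi_t'(t)$. Therefore
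\[
\mu'(t_1)=\omega(\partial_t\xi_t,\xi_t)\big|_{t=t_1}=\<\xi'(t_1),\xi'(t_1)\> .
\]
So this quadratic form is definite on the real part of $K$, and hence non-degenerate on $K$.

As $\Lambda(t_2)$ is Lagrangian, the values at $t_1$ of its elements form the orthogonal complement of $K'$ in $\gamma'(t_1)^\perp$. This complement is transversal to $K'$. It follows that $\theta(t-t_2)$ vanishes at $t_1$ to order exactly $\dim K$. Thus $\dim K=m\le n$ for all real geodesics close to $\gamma$. For the complex ones, $\dim K\ge m$ by the identity theorem, and $\dim K\le m$ by semicontinuity.

Now consider the geodesics $\gamma_u$ close to $\gamma$ with $\gamma_u(t_2)=\gamma(t_2)$, parametrised by their unit velocities $u$ at $t_2$. The map $u\mapsto\gamma_u(t_1)$ has constant rank $n-m$, so its image is locally a complex submanifold $P$. The normal space of $P$ at $\gamma(t_1)$ is $\mathcal{N}=\bc\gamma'(t_1)\oplus K'$; it is non-degenerate and has dimension $m+1$. By the Gauss lemma, $u\mapsto\gamma_u'(t_1)$ maps into the unit normal bundle of $P$. It is an immersion between manifolds of dimension $n$, and so it is locally biholomorphic. Thus along each $\gamma_u$, the fields in $\Lambda(t_2)$ are exactly the variation fields of unit speed geodesics normal to $P$.

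Let $\Delta$ be the Jacobian of the normal exponential map of $P$, restricted to $\mathcal{N}$ and normalised by $\Delta(0)=1$. It is holomorphic near $0$. For a unit vector $\nu\in\mathcal{N}$, the function $\rho^m\Delta(\rho\nu)$ is the determinant of a basis of those variation fields. So for $\nu$ close to $\gamma'(t_1)$,
\[
\rho^m\Delta(\rho\nu)=C\,\theta(z+\rho),\qquad C=m!/\theta^{(m)}(z).
\]
Hence each homogeneous component of $\Delta$ is constant on an open subset of the complex unit sphere of $\mathcal{N}$. This sphere is connected, as $m\ge1$. So the components are constant on it, and those of odd degree vanish. Thus $\rho^{-m}\theta(z+\rho)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
Suppose that $r=\infty$. By Lemma~\ref{l:reflect}, $\theta(t)/t^n$ is an even entire function of exponential type without zeros. So $\theta(t)=t^n$. The first two Ledger formulas \cite[Chapter~6]{Bes} then give $\Tr\tR_v=\Tr\tR_v^2=0$, and $\tM$ is flat.

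So $r<\infty$, and we scale the metric to make $2r=\pi$. If $z$ is a zero with $\Im z=\pi$, then Lemma~\ref{l:reflect} and the parity of $\theta$ give $\theta(t+2z)=\pm\theta(t)$. In particular $\theta(t+2\pi i)=\pm\theta(t)$. If $z=x+\pi i$, we get $\theta(2x)=\pm\theta(0)=0$, so $x=0$.

Therefore the only zeros with $0\le\Im z\le\pi$ are $0$ and $\pi i$. By parity and periodicity, the zeros of $\theta$ are the even multiples of $\pi i$, of order $n$, and the odd ones, of some order $q$ with $1\le q\le n$. The quotient of $\theta$ by $\sinh^n(t/2)\cosh^q(t/2)$ is an even entire function of order at most one without zeros. By Hadamard's theorem it is constant, and its value at $0$ is $2^n$.
\end{proof}

\section{Totally geodesic submanifolds of finite volume}
\label{s:finite}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
If the universal cover of the ambient space is flat or compact, then it is Euclidean or rank-one symmetric \cite{Sz}, and the claim is well known. Otherwise we normalise its metric as in Theorem~\ref{t:density}.

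Let $\dim M=k+1$ and let $v$ be a unit vector tangent to $M$. Along its geodesic, the Jacobi equation splits into a part tangent to $M$ and a part normal to $M$. Let $F_v(t,s)$ and $G_v(t,s)$ be the determinants, at $t$, of the two parts of the Jacobi tensor which vanishes at $s$ and has derivative $\mathrm{id}$ there. Then
\begin{equation}\label{eq:FG}
F_v(t,s)\,G_v(t,s)=\theta(t-s).
\end{equation}

By Theorem~\ref{t:density}, the coefficients of \eqref{eq:system} are Laurent polynomials in $e^{t/2}$. By Lemma~\ref{l:isolated}, $p(t)$ is then an algebraic function of $e^{t/2}$. So is the block $\mathcal{S}_1$ of the matrix $\mathcal{S}=\mathcal{B}^{-1}\mathcal{A}$ which corresponds to $M$. The Jacobi tensor vanishing at $s$ is $\mathcal{B}(t)(\mathcal{S}(t)-\mathcal{S}(s))\mathcal{B}(s)^\top$, and so
\[
F_v(t,s)^2=\frac{\det(\mathcal{S}_1(t)-\mathcal{S}_1(s))^2}{\det\mathcal{S}_1'(t)\,\det\mathcal{S}_1'(s)} .
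\]
Hence for a fixed $u>0$, the positive analytic function $f(s)=F_v(s+u,s)$ is algebraic in $e^{s/2}$. In particular it has a limit in $[0,\infty]$ as $s\to+\infty$.

Let $\phi_s$ be the geodesic flow of $M$, so that $f(s)=F_{\phi_sv}(u,0)$. As $M$ has finite volume, almost every $v$ is recurrent: $\phi_{c_l}v\to v$ for some sequence $c_l\to+\infty$. For such $v$ we have $f(s)=\lim_l f(s+c_l)$ for every $s$, so $f$ is constant. By continuity, $F_v(t,s)=F_v(t-s)$ for all $v$, and by \eqref{eq:FG} the same holds for $G_v$.

The translates of $F_v$ span a finite-dimensional space, as they are combinations of the minors of a fundamental solution of the Jacobi equation. So $F_v$ is an exponential polynomial, and so is $G_v$. Moreover, $F_v(t)/t^k$ is even and equals $1$ at $t=0$. By \eqref{eq:FG}, Theorem~\ref{t:density} and Hadamard's theorem,
\[
F_v(t)=t^k\prod_{l\ge1}\Big(1+\frac{t^2}{\pi^2l^2}\Big)^{k_l(v)},\qquad k_l(v)\in\{0,1,\dots,n\}.
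\]
The map sending a sequence $(k_l)\in\{0,\dots,n\}^{\mathbb{N}}$ to the Taylor series of this product is continuous and injective on a compact space. So it is a homeomorphism onto its image. The Taylor coefficients of $F_v$ are continuous in $v$, hence so are the integers $k_l(v)$. They are constant, because the unit tangent bundle of $M$ is connected. Thus the volume density $F_v$ of $M$ does not depend on $v$, and $M$ is harmonic.
\end{proof}

\begin{thebibliography}{CDKR}

\bibitem[Bes]{Bes}
A.\,L.\,Besse, \emph{Manifolds all of whose geodesics are closed}. Ergeb. Math. Grenzgeb. 93, Springer-Verlag, Berlin, 1978.

\bibitem[BPV]{BPV}
J.\,Berndt, F.\,Pr\"ufer, L.\,Vanhecke, \emph{Totally geodesic submanifolds of symmetric-like Riemannian manifolds}, Tsukuba J. Math. \textbf{22} (1998), 463--475.

\bibitem[BTV]{BTV}
J.\,Berndt, F.\,Tricerri, L.\,Vanhecke, \emph{Generalized Heisenberg groups and Damek-Ricci harmonic spaces}. Lecture Notes in Math. 1598, Springer-Verlag, Berlin, 1995.

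\bibitem[CDKR]{CDKR}
M.\,Cowling, A.\,H.\,Dooley, A.\,Kor\'anyi, F.\,Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. \textbf{87} (1991), 1--41.

\bibitem[CH]{CH}
B.\,Csik\'os, M.\,Horv\'ath, \emph{Sphere-like isoparametric hypersurfaces in Damek-Ricci spaces}, arXiv:2401.00838.

\bibitem[DR]{DR}
E.\,Damek, F.\,Ricci, \emph{A class of nonsymmetric harmonic Riemannian spaces}, Bull. Amer. Math. Soc. (N.S.) \textbf{27} (1992), 139--142.

\bibitem[Heb]{Heb}
J.\,Heber, \emph{On harmonic and asymptotically harmonic homogeneous spaces}, Geom. Funct. Anal. \textbf{16} (2006), 869--890.

\bibitem[KNP]{KNP}
S.\,Kim, Y.\,Nikolayevsky, J.\,H.\,Park, \emph{Totally geodesic submanifolds of Damek-Ricci spaces and Einstein hypersurfaces of the Cayley projective plane}, arXiv:1902.08396.

\bibitem[Kn]{Kn}
G.\,Knieper, \emph{New results on noncompact harmonic manifolds}, Comment. Math. Helv. \textbf{87} (2012), 669--703.

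\bibitem[KP]{KP}
G.\,Knieper, N.\,Peyerimhoff, \emph{Noncompact harmonic manifolds}, arXiv:1302.3841.

\bibitem[LS]{LS}
L.\,Lempert, R.\,Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge-Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. \textbf{290} (1991), 689--712.

\bibitem[Mok]{Mok}
N.\,Mok, \emph{Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. \textbf{14} (2012), 1617--1656.

\bibitem[Nik]{Nik}
Y.\,Nikolayevsky, \emph{Two theorems on harmonic manifolds}, Comment. Math. Helv. \textbf{80} (2005), 29--50.

\bibitem[Rou]{Rou}
F.\,Rouvi\`ere, \emph{X-ray transform on Damek-Ricci spaces}, Inverse Probl. Imaging \textbf{4} (2010), 713--720.

\bibitem[Sz]{Sz}
Z.\,I.\,Szab\'o, \emph{The Lichnerowicz conjecture on harmonic manifolds}, J. Differential Geom. \textbf{31} (1990), 1--28.

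\bibitem[Wol]{Wol}
J.\,A.\,Wolf, \emph{Elliptic spaces in Grassmann manifolds}, Illinois J. Math. \textbf{7} (1963), 447--462.

\end{thebibliography}
\end{document}
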